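\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PR}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\widetilde w}

\title{The Lorentz mirror walk is polynomially sub-ballistic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove power-law upper bounds on transport in the Lorentz mirror model on $\Z^d$, in any dimension $d\ge2$ and without any smallness assumption on the density of mirrors. Set $\alpha=(d-1)/(4d)$. A ray entering a slab of thickness $r$ passes through it with probability at most $Cr^{-\alpha}$, and the position $X_n$ of a ray after $n$ steps satisfies $\E\|X_n\|^2\le Cn^{2-\alpha}$. Along a sequence of thicknesses, the transmission exponent may be taken within $O(d^{-1/2})$ of the value one predicted by Fick's law.
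\end{abstract}

\maketitle

\section{Introduction}

Ruijgrok and Cohen \cite{RC} proposed the mirror model as a lattice version of the Lorentz gas. A ray of light travels among fixed, randomly oriented mirrors, and the question is whether this deterministic and reversible motion obeys the laws of diffusion. The model is hard to analyse because a mirror acts in the same way at every visit, so that the ray never forgets its past.

\subsection{The model and the results}
Let $d\ge2$. A \emph{mirror} at a site of $\Z^d$ is a partition of the $2d$ incident edges into $d$ pairs. The sites carry independent and identically distributed mirrors. Our only assumption on their law is that, for some $\kappa>0$,
\begin{equation}\label{ell}
\text{any two edges at a site are paired with probability at least $\kappa$.}
\end{equation}
No symmetry is required. The assumption holds for the planar model of \cite{RC} at every density $p\in(0,1)$. It also holds, for every $d$ and every $p\in(0,1]$, when a site has a uniformly random mirror with probability $p$ and otherwise pairs opposite edges.

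A \emph{ray} that arrives at a site along an edge leaves along the paired edge. Let $(X_n)_{n\ge0}$ be the successive positions of the ray that leaves $X_0=0$ along a given edge. Let $\tau_r$ be the probability that a ray entering the slab $\Z^{d-1}\times\{1,\ldots,r\}$ through a given edge of one face first leaves it through the other face. Throughout,
$$
\alpha=\frac{d-1}{4d}\,.
$$

\begin{theorem}\label{main}
There exists $C=C(d,\kappa)$ such that, for each $r\ge1$,
$$
\tau_r\le Cr^{-\alpha}\,.
$$
\end{theorem}

The theorem bounds the displacement of the ray. We write $\|\cdot\|$ for the supremum norm.

\begin{corollary}\label{disp}
There exists $C=C(d,\kappa)$ such that, for all $n,R\ge1$,
$$
\PR\Big(\max_{m\le n}\|X_m\|\ge R\Big)\le CnR^{-1-\alpha}
\qquad\text{and}\qquad
\E\|X_n\|^2\le Cn^{2-\alpha}\,.
$$
Almost surely, $\|X_n\|\le n^{1/(1+\alpha)+o(1)}$.
\end{corollary}

In dimension three, these bounds read $\tau_r\le Cr^{-1/6}$ and $\|X_n\|\le n^{6/7+o(1)}$. In high dimensions, a much better exponent is available along a subsequence.

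\begin{theorem}\label{high}
Let $a\in(0,1)$ satisfy $(1-a)^2(d-1)>2a(3+2a)$. Then $\tau_r\le r^{-a}$ for infinitely many $r$. In particular, for $d\ge12$ one may take $a=1-\sqrt{10/(d-1)}$.
\end{theorem}

\subsection{Conjectures on transport}
If the two faces of the slab are coupled to particle reservoirs, the mean stationary current is $\tau_r$ times the difference of their densities. Fick's law is thus the prediction that $\tau_r$ has order $1/r$. Chiffaudel and Lefevere \cite{CL} discuss this criterion and give numerical evidence for it in dimension three. In the plane, every ray is conjectured to be periodic. Our results fall short of these predictions: they exclude transport that is ballistic or nearly so, but not all superdiffusive behaviour.

Periodicity is known in the plane when every site carries a diagonal mirror, a case that reduces to critical bond percolation \cite[Section 13.3]{G}. Kozma and Sidoravicius \cite{KS} proved a lower bound of order $1/r$, valid at every density, on the probability that the planar ray reaches distance $r$. Quas \cite{Q} established an ergodicity property of the ray conditioned to be unbounded. Ergodic arguments bear on the velocity of the ray, but they carry no rate.

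In higher dimensions, Lefevere \cite{L} proved Fick's law for a related lattice Lorentz gas with $d\ge7$. For the mirror model itself, Elboim, Gloria and Hern\'andez \cite{EGH} proved that, when $d\ge4$ and the density $p$ is small, the ray is diffusive on time scales given by arbitrary powers of $1/p$. We know of no earlier power-law upper bound that holds at all times and at a general density.

\subsection{Open problems}
The natural goal is the upper bound in Fick's law.
\medbreak
\noindent\textbf{Question 1.} Show that $\tau_r\le C/r$ when $d\ge3$.
\medbreak
The proof of Theorem~\ref{high} does not control $\tau_r$ after a range of scales on which it has decayed quickly.
\medbreak
\noindent\textbf{Question 2.} Does the bound in Theorem~\ref{high} hold for all large $r$?
\medbreak
We join two rays by means of a single mirror, an operation with no exact counterpart in the continuum.
\medbreak
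\noindent\textbf{Question 3.} Prove Theorem~\ref{main} for the Lorentz gas with Poisson scatterers.

\section{Preliminaries}

\subsection{Notation}
The last coordinate of a site is its \emph{height}, and the first $d-1$ coordinates form its \emph{lateral position}. For integers $s<t$, let $\Sigma(s,t)$ be the slab of sites with height in $\{s+1,\ldots,t\}$. An edge between heights $t$ and $t+1$ is said to have \emph{level} $t$. Constants $c,C$ depend only on $d$ and $\kappa$ unless otherwise stated.

A \emph{route} is a sequence $\gamma=(f_0,\ldots,f_n)$ of directed edges, no two with the same underlying edge, such that the head $x_i$ of $f_{i-1}$ is the tail of $f_i$ for $1\le i\le n$. Its \emph{sites} are $x_1,\ldots,x_n$, and each index $i$ is a \emph{visit} to $x_i$. The route is \emph{lit} if the mirror at $x_i$ pairs $f_{i-1}$ with $f_i$ for every $i$. Its \emph{weight} $w(\gamma)$ is the probability that it is lit. This is a product over the distinct sites of $\gamma$, and it is invariant under translation and reversal.

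The mirrors partition the edges of $\Z^d$ into closed or doubly infinite trails. A ray that enters a slab and later leaves it therefore traces a lit route.

\subsection{Crossings}
A \emph{crossing of height $r$} is a route whose sites lie in $\Sigma(0,r)$, whose first edge has level $r$ and whose last edge has level $0$. Crossings are thus oriented downwards. The \emph{total weight} of a family of crossings is the sum of the weights of its members, counted up to lateral translation. The total weight of all crossings of height $r$ is $\tau_r$, whichever face is used in the definition of $\tau_r$. This sequence is non-increasing. We set $\tau_0=1$ and
$$
U_R=\sum_{r=0}^R\tau_r\,.
$$

We use the decomposition that Kesten \cite{K} introduced for self-avoiding bridges. Call $t$ a \emph{cut level} of a crossing if the crossing has exactly one edge of level $t$. A crossing of height $r$ is \emph{irreducible} if its only cut levels are $0$ and $r$. The cut levels divide any crossing into irreducible \emph{pieces}, and any finite sequence of irreducible crossings may be stacked to form a crossing. Distinct pieces have no site in common, so the weight of a crossing is the product of the weights of its pieces.

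\begin{lemma}\label{kesten}
The irreducible crossings have total weight at most one.
\end{lemma}
\noindent{\bf Proof.}
Let $F(z)$ be their generating function, counted with weight and by height. For $0<z<1$, the decomposition gives $\sum_{n\ge0}F(z)^n=\sum_{r\ge0}\tau_rz^r<\infty$. Hence $F(z)<1$, and we let $z$ increase to one. \qed
\medbreak

For $1\le j\le d-1$, a \emph{$j$-jog} is a crossing of height one with three edges, the middle one having direction $e_j$ or $-e_j$. Both $j$-jogs are irreducible, and each has weight at least $\kappa^2$ by \eqref{ell}.

\begin{definition}
Let $1\le h\le r$ and $k\ge1$ be integers, and let $\ell>0$. A crossing of height $r$ is \emph{$(h,k)$-flexible} if, for each $j$, at least $k$ of its pieces are $j$-jogs lying in $\Sigma(0,h)$. It is \emph{$(h,\ell)$-short} if it makes at most $\ell$ visits to $\Sigma(0,h)$. Let $G_r(h,k,\ell)$ be the total weight of the crossings of height $r$ with both properties.
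\end{definition}

\subsection{The main elements and an outline of their proofs}
The first element says that slow decay of $\tau_r$ makes many crossings flexible and short.

\begin{proposition}\label{typical}
Let $b_r(h,k)$ be the total weight of the crossings of height $r$ that are not $(h,k)$-flexible.
\begin{enumerate}
\item The crossings of height $r$ that are not $(h,\ell)$-short have total weight at most $dh/\ell$.
\item For $R>h$, we have $\displaystyle\sum_{r=h+1}^Rb_r(h,k)\le\Big(\frac{4k}{\kappa^2U_h}+\frac{2d}{k}\Big)U_R$.
\item We have $\displaystyle\sum_{r\ge1}b_r(r,k)\le dk/\kappa^2$.
\end{enumerate}
\end{proposition}

The second element is the heart of the paper. It shows that such crossings force other rays to turn back.

\begin{proposition}\label{turn}
There exists $K=K(d,\kappa)$ with the following property. If $h<r$ and $G=G_r(h,k,\ell)\ge Kk^{-(d-1)/2}$, then
$$
\tau_{r-h}-\tau_r\ge\frac{\kappa\,G^2}{4\ell}\,.
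$$
\end{proposition}

The left-hand side is the probability that a ray from the top face reaches $\Sigma(0,h)$ but fails to cross $\Sigma(0,r)$. To produce such a ray, we fix the mirrors above height $h$, and give each ray from the top face its own independent copy of the mirrors in $\Sigma(0,h)$. The jogs spread the exit point of a flexible crossing over about $k^{(d-1)/2}$ positions. Once this number exceeds $1/G$, the Cauchy--Schwarz inequality shows that distinct rays often leave through the same edge. Two such rays have a site of $\Sigma(0,h)$ in common. Before they meet they use disjoint parts of that slab, so their independent copies may be merged into one. A single mirror at the meeting point then sends the first ray back along the second.

Duminil-Copin and Hammond \cite{DH} proved that self-avoiding walk is sub-ballistic by combining Kesten's decomposition with a surgery that makes the path turn, and by counting the preimages of the surgery. The same two techniques are combined here, with a different surgery. The use of local patterns as independent coins goes back to \cite{K}, and was applied to delocalize an endpoint in \cite{DGHM}.

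\subsection{Deducing Theorem~\ref{main}}
Let $A\ge3$, and suppose that $\tau_r>Ar^{-\alpha}$ for some $r\ge1$. Let $R$ be the least such $r$, and set $t=\tau_R$. We will show that
\begin{equation}\label{goal}
R\le Ct^{-1/\alpha}\,,
\end{equation}
with $C$ independent of $A$. Since $t>AR^{-\alpha}$, this gives $A<C^\alpha$, and the theorem follows.

With $K_1=\max\{128d,(2K)^{2/(d-1)}\}$, set
$$
k=\big\lceil K_1t^{-2/(d-1)}\big\rceil\,,\qquad
h=\Big\lceil\frac{256k}{\kappa^2t}\Big\rceil\,,\qquad
\ell=\frac{4dh}{t}\,.
$$
Then $Kk^{-(d-1)/2}\le t/2$ and $h\le Ct^{-1-2/(d-1)}$. As $1/\alpha=4+4/(d-1)$, it suffices to prove that $R\le Ch^2t^{-2}$. We may thus assume that $h\le R/4$.

The minimality of $R$ and the bounds $\alpha<1/4$ and $Rt\ge3$ yield
$$
U_R\le2+\frac{AR^{1-\alpha}}{1-\alpha}\le2+\tfrac43Rt\le2Rt\,.
$$
Also $U_h\ge ht$, by monotonicity. Proposition~\ref{typical}(2) now gives
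$$
\sum_{r=h+1}^Rb_r(h,k)\le\Big(\frac1{64}+\frac1{64}\Big)2Rt=\frac{Rt}{16}\,.
$$
Hence $b_r(h,k)>t/4$ for at most $R/4$ values of $r\in(h,R]$. By Proposition~\ref{typical}(1), at least $R/4$ integers $r\in(R/2,R]$ satisfy
$$
G_r(h,k,\ell)\ge\tau_r-t/4-t/4\ge t/2\,.
$$
For each of them, Proposition~\ref{turn} applies and gives $\tau_{r-h}-\tau_r\ge\kappa t^3/(64dh)$.

On the other hand, by telescoping and the minimality of $R$,
$$
\sum_{R/2<r\le R}(\tau_{r-h}-\tau_r)\le\sum_{R/2-h<s\le R/2}\tau_s\le hA(R/4)^{-\alpha}\le2ht\,.
$$
Every term on the left is non-negative. Therefore $R\le512\,dh^2/(\kappa t^2)$, which proves \eqref{goal}. \qed

\subsection{Structure of the paper}
Propositions~\ref{typical} and~\ref{turn} are proved in Sections~\ref{sec:ren} and~\ref{sec:turn}. Section~\ref{sec:cor} contains the derivations of Corollary~\ref{disp} and Theorem~\ref{high}.

\section{Abundance of flexible crossings}\label{sec:ren}

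\noindent{\bf Proof of Proposition~\ref{typical}(1).}
Each of the $d$ pairs of edges at a site is used by at most one lit crossing of height $r$. All lit crossings together thus visit a given site at most $d$ times. By lateral translation invariance, the expected number of their visits to a given site of height $s$ equals
$$
\sum_\gamma w(\gamma)\,\#\{\text{visits of $\gamma$ to height $s$}\}\,,
$$
where $\gamma$ runs over the crossings with a given first edge. We sum over $1\le s\le h$ and apply Markov's inequality. \qed
\medbreak

For the other two parts we use a renewal process. By Lemma~\ref{kesten}, there are independent and identically distributed $\beta_1,\beta_2,\ldots$, each equal to the irreducible crossing $\beta$ with probability $w(\beta)$. Any remaining probability is given to an extra symbol, of infinite height. Let $S_n$ be the sum of the first $n$ heights, with $S_0=0$.

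Stack the pieces upwards, with $\beta_1$ at the bottom. A given crossing then occurs as an initial part of the stack with probability equal to its weight. In particular, $\PR(S_n=r\text{ for some }n)=\tau_r$. Each $\beta_n$ is a $j$-jog with probability at least $2\kappa^2$.
\medbreak

\noindent{\bf Proof of Proposition~\ref{typical}(2).}
Let $T=\min\{n:S_n>h\}$. Let $B$ be the event that, for some $j$, fewer than $k$ of $\beta_1,\ldots,\beta_{T-1}$ are $j$-jogs. For $r>h$,
$$
b_r(h,k)=\PR\big(B\cap\{S_n=r\text{ for some }n\}\big)\,.
$$
The event $B$ is determined at the stopping time $T$. Given $\beta_1,\ldots,\beta_T$, the expected number of $n\ge T$ with $S_n\le R$ is at most $U_R$. Hence
\begin{equation}\label{sumb}
\sum_{r=h+1}^Rb_r(h,k)\le\PR(B)\,U_R\,.
\end{equation}

Let $Y_n$ be the minimum of $h+1$ and the height of $\beta_n$. We have $\E T=\sum_{n\ge0}\PR(S_n\le h)=U_h$ and $Y_1+\cdots+Y_T\le2h+1$. Wald's identity gives $\E Y_1\le2(h+1)/U_h$. Set $m=\lceil k/\kappa^2\rceil\le2k/\kappa^2$. Then
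$$
\PR(S_m>h)=\PR(Y_1+\cdots+Y_m\ge h+1)\le\frac{2m}{U_h}\le\frac{4k}{\kappa^2U_h}\,.
$$
The number of $j$-jogs among $\beta_1,\ldots,\beta_m$ is binomial with mean at least $2k$. By Chebyshev's inequality, it is less than $k$ with probability at most $2/k$. If $B$ occurs and $S_m\le h$, then this number is less than $k$ for some $j$. Thus $\PR(B)\le4k/(\kappa^2U_h)+2d/k$, and \eqref{sumb} completes the proof. \qed
\medbreak

\noindent{\bf Proof of Proposition~\ref{typical}(3).}
The sum is at most the expected number of $n\ge1$ such that, for some $j$, fewer than $k$ of $\beta_1,\ldots,\beta_n$ are $j$-jogs. For each $j$, the mean waiting time for the $k$th $j$-jog is at most $k/\kappa^2$. \qed

\section{Joining two crossings}\label{sec:turn}

In this section we prove Proposition~\ref{turn}. We call $\Sigma(0,h)$ the \emph{base}, and let $\mathcal F$ be the $\sigma$-algebra generated by the mirrors in $\Sigma(h,r)$. For a route $\gamma$ with sites in $\Sigma(0,r)$, set
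$$
\wt(\gamma)=\PR(\gamma\text{ is lit}\mid\mathcal F)\,.
$$
This vanishes if $\gamma$ disagrees with a mirror above the base. Otherwise, it is the product of the factors of $w(\gamma)$ that belong to sites of the base.

For $x,z\in\Z^{d-1}$, let $\mathcal G(x,z)$ be the set of $(h,k)$-flexible and $(h,\ell)$-short crossings of height $r$ whose first and last edges have lateral positions $x$ and $z$. Set
$$
g(x,z)=\sum_{\gamma\in\mathcal G(x,z)}\wt(\gamma)\,.
$$
Two distinct crossings with the same first edge, or the same last edge, cannot both be lit. Hence $\sum_zg(x,z)\le1$ and $\sum_xg(x,z)\le1$. By translation invariance,
\begin{equation}\label{mean}
\E\sum_xg(x,0)=\E\sum_zg(0,z)=G\,.
\end{equation}

\begin{lemma}\label{spread}
There exists $K=K(d,\kappa)$ such that, almost surely, for all $x$ and $z$,
$$
g(x,z)\le\tfrac12Kk^{-(d-1)/2}\,.
$$
\end{lemma}
\noindent{\bf Proof.}
Let $\gamma\in\bigcup_z\mathcal G(x,z)$, and consider a piece of $\gamma$ that is a $j$-jog in the base. We \emph{flip} it by replacing it with the other $j$-jog, keeping the earlier part of $\gamma$ fixed and translating the later part by $2e_j$ or $-2e_j$. The later part lies strictly below the jog. The result is therefore again a flexible and short crossing, and its visits above the base are unchanged.

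Flips partition $\bigcup_z\mathcal G(x,z)$ into classes. The members of a class are indexed by the signs of the jogs in the base, and on each class $\wt$ is a constant multiple of the product of the weights of these jogs. If this constant is non-zero, normalize $\wt$ to a probability measure on the class. The signs are then independent, and each takes either value with probability at least $\kappa^2$.

Up to an additive constant, the $j$th coordinate of the exit position is the sum of the signs of the $j$-jogs in the base. These $d-1$ sums are independent, and each has at least $k$ identically distributed terms. By the usual bound on binomial probabilities, any given exit position has probability at most $Ck^{-(d-1)/2}$. Summing over the classes and using $\sum_zg(x,z)\le1$ gives the lemma. \qed
\medbreak

Define the $\mathcal F$-measurable random variable
$$
I=\sum_{x\ne0}\ \sum_zg(0,z)\,g(x,z)\,.
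$$

\begin{lemma}\label{collide}
If $G\ge Kk^{-(d-1)/2}$, then $\E I\ge G^2/2$.
\end{lemma}
\noindent{\bf Proof.}
By translation invariance,
$$
\E I=\E\sum_{x\ne x'}g(x,0)g(x',0)=\E\Big[\Big(\sum_xg(x,0)\Big)^2\Big]-\E\sum_xg(x,0)^2\,.
$$
The first term is at least $G^2$, by \eqref{mean} and the Cauchy--Schwarz inequality. The second is at most $\frac12Kk^{-(d-1)/2}G\le G^2/2$, by \eqref{mean} and Lemma~\ref{spread}. \qed
\medbreak

A \emph{return} is a route with sites in $\Sigma(0,r)$ that visits the base, whose first edge is the level-$r$ edge at lateral position $0$, and whose last edge also has level $r$. At most one return is lit. If one is, then the ray entering at position $0$ crosses $\Sigma(h,r)$ but not $\Sigma(0,r)$. Consequently,
\begin{equation}\label{ret}
\E\sum_{\eta\text{ a return}}\wt(\eta)\le\tau_{r-h}-\tau_r\,.
\end{equation}

\begin{lemma}\label{splice}
Almost surely, $\displaystyle I\le\frac{2\ell}{\kappa}\sum_{\eta\text{ a return}}\wt(\eta)$.
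\end{lemma}
\noindent{\bf Proof.}
Fix the mirrors above the base. The quantity $I$ is the sum of $\wt(\gamma)\wt(\gamma')$ over the pairs $\gamma\in\mathcal G(0,z)$ and $\gamma'\in\mathcal G(x,z)$ with $x\ne0$ and $z$ arbitrary. Consider a pair for which this product is positive. Write $f_i,x_i$ for the edges and sites of $\gamma$, and $f'_i,x'_i$ for those of $\gamma'$.
\medbreak
\noindent{\bf Step 1: cutting.}
The two crossings have the same last site, which lies in the base. Let $i$ be the least index such that $u:=x_i$ lies in the base and is a site of $\gamma'$. Let $i'$ be the least index with $x'_{i'}=u$. Since $h<r$, both indices are at least two. Define the routes
$$
\sigma=(f_0,\ldots,f_{i-1})\,,\qquad\sigma'=(f'_0,\ldots,f'_{i'-1})\,.
$$
Both end with an edge pointing to $u$. By construction,
\begin{equation}\label{disj}
\begin{gathered}
\text{$u$ is a site of neither $\sigma$ nor $\sigma'$, and}\\
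\text{$\sigma$ and $\sigma'$ have no common site in the base.}
\end{gathered}
\end{equation}
As $\wt(\sigma)$ and $\wt(\sigma')$ are positive, the mirrors in the base can be chosen so that both routes are lit. Fix such a choice for the next step.
\medbreak
\noindent{\bf Step 2: the two routes share no edge.}
Suppose that $f_m$ and $f'_{m'}$ have the same underlying edge, where $m<i$ and $m'<i'$.

If they have the same direction, follow the ray backwards from this edge until it leaves $\Sigma(0,r)$. We find that $f_0=f'_0$, contrary to $x\ne0$.

If they have opposite directions, then after $f_m$ the ray visits $x'_{m'},\ldots,x'_1$ and leaves $\Sigma(0,r)$. But $\sigma$ is lit, so after $f_m$ this ray reaches $u$ before leaving the slab. Then $u$ is a site of $\sigma'$, contrary to \eqref{disj}.
\medbreak
\noindent{\bf Step 3: joining and counting.}
Let $\eta$ be $\sigma$ followed by the reversal of $\sigma'$. By Step 2, it is a route, and hence a return. It agrees with the mirrors above the base, and it visits $u$ exactly once. By \eqref{disj} and \eqref{ell},
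\begin{equation}\label{weight}
\wt(\eta)\ge\kappa\,\wt(\sigma)\,\wt(\sigma')\,.
\end{equation}
Since $\gamma$ and $\gamma'$ are short, $\eta$ makes at most $2\ell$ visits to the base. Specifying which of these is the visit to $u$ determines $\sigma$ and $\sigma'$. A given $\eta$ thus arises from at most $2\ell$ pairs $(\sigma,\sigma')$.

Finally, the events that the various crossings extending $\sigma$ are lit are disjoint, and each implies that $\sigma$ is lit. The sum of $\wt(\gamma)$ over these crossings is therefore at most $\wt(\sigma)$, and likewise for $\sigma'$. So the pairs $(\gamma,\gamma')$ that lead to a given $(\sigma,\sigma')$ contribute at most $\wt(\sigma)\wt(\sigma')$ to $I$. Together with \eqref{weight}, this proves the lemma. \qed
\medbreak

\noindent{\bf Proof of Proposition~\ref{turn}.}
Lemmas~\ref{collide} and~\ref{splice} and the bound \eqref{ret} give
$$
\frac{G^2}2\le\E I\le\frac{2\ell}\kappa\,(\tau_{r-h}-\tau_r)\,. \qquad\qed
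$$

\section{Deriving Corollary~\ref{disp} and Theorem~\ref{high}}\label{sec:cor}

\noindent{\bf Proof of Corollary~\ref{disp}.}
The case $R=1$ is trivial, so let $R\ge2$ be an integer and set $s=\lfloor R/2\rfloor$. Call an upward edge of level $j$ \emph{transmitting} if the ray that it sends into $\Sigma(j,j+s)$ first leaves this slab through the top. Each upward edge is transmitting with probability $\tau_s$.

Let $\Phi$ send a directed edge to the next edge of its ray. This map is a bijection of the directed edges, and its construction commutes with translations. Summing over the value of $\Phi^mf$ and translating its tail to the origin, we obtain, for every $m\ge0$,
$$
\sum_{f\text{ with tail }0}\PR(\Phi^mf\text{ is transmitting})=\sum_{f\text{ with tail }0}\PR(f\text{ is transmitting})=\tau_s\,.
$$
The expected number of transmitting edges among the first $n$ steps of $X$ is thus at most $n\tau_s$.

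Suppose that $X$ reaches height $R$ by time $n$. For each $0\le j<R-s$, its last upward step of level $j$ before first reaching height $R$ is transmitting. By Markov's inequality and Theorem~\ref{main}, this event has probability at most
$$
\frac{n\tau_s}{R-s}\le CnR^{-1-\alpha}\,.
$$
Assumption \eqref{ell} does not single out a direction, so the same bound holds in each of the $2d$ coordinate directions. This proves the first assertion.

Since $\|X_n\|\le n$, we obtain $\E\|X_n\|^2\le\sum_{R=1}^n2R\cdot CnR^{-1-\alpha}\le C'n^{2-\alpha}$. The almost sure bound follows from the Borel--Cantelli lemma, applied along powers of two with $R=n^{1/(1+\alpha)+\varepsilon}$ for each $\varepsilon>0$. \qed
\medbreak

\noindent{\bf Proof of Theorem~\ref{high}.}
Here constants may also depend on $a$. Suppose that $\tau_r>r^{-a}$ for all large $r$. Set $b=(1-a)(d-1)/2$. The hypothesis on $a$ is equivalent to $(2+3a)/(1-a)<(b-a)/a$. We may thus fix $\lambda>2$ such that
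\begin{equation}\label{lam}
\lambda(1-a)>2+3a\qquad\text{and}\qquad\lambda a+a<b\,.
\end{equation}

Let $H$ be a large integer, and set $k=\lfloor\kappa^2H^{1-a}/(8d)\rfloor$. By Proposition~\ref{typical}(3), some $h\in(H,2H]$ satisfies
$$
b_h(h,k)\le\frac{dk}{\kappa^2H}\le\frac{H^{-a}}8\le\frac{\tau_h}4\,.
$$
Set $\ell=4dh/\tau_h\le CH^{1+a}$. Proposition~\ref{typical}(1) gives $G_h(h,k,\ell)\ge\tau_h/2$. An arbitrary crossing of height $r-h$ may be stacked on any of the crossings counted here, so that, for $r>h$,
$$
G_r(h,k,\ell)\ge\tau_{r-h}\,\tau_h/2\,.
$$

Let $J=\lceil H^{\lambda-1}\rceil$. For $r\in\{2h,3h,\ldots,Jh\}$, the right-hand side is at least $cH^{-\lambda a-a}$. By \eqref{lam}, this exceeds $Kk^{-(d-1)/2}$ when $H$ is large, because the latter quantity is at most $CH^{-b}$. Proposition~\ref{turn} then yields
$$
\frac1{\tau_r}-\frac1{\tau_{r-h}}\ge\frac{\tau_{r-h}-\tau_r}{\tau_{r-h}^2}\ge\frac{\kappa\tau_h^2}{16\ell}\ge cH^{-1-3a}\,.
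$$
Summing over these values of $r$, we find that
$$
CH^{\lambda a}\ge\frac1{\tau_{Jh}}\ge cH^{\lambda-2-3a}\,.
$$
For large $H$ this contradicts \eqref{lam}. The last assertion of the theorem holds because $2a(3+2a)<10$ for $a\in(0,1)$. \qed

\end{document}
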